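\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,geometry,parskip}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\square$}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Every equilibrium of the oral double auction\\ is nearly competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the oral double auction as a game in which traders call out bids and asks over time and leave once they have traded. We prove that, with independent private valuations, \textit{every} sequential equilibrium is nearly efficient and has nearly competitive prices, provided that the market is large and thick, the price grid is fine, and the auctioneer waits long enough before closing. Strategies may be mixed, asymmetric and history dependent, and nothing is assumed about the order of trade. Parallel bounds hold for any number of traders when valuations are commonly known, and hold in the long run when valuations are private and traders learn from repeated play. If departing traders are replaced, a wide range of non-competitive prices can be sustained instead.
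\end{abstract}

\newpage

\section{Introduction}\label{intro}

Looking back on his first market experiment, \citet[p.~156]{smith1991} confessed: `I am still recovering from the shock of the experimental results.' He had given each of his students a private valuation and let them call out bids and asks. None of them could see the supply and demand curves, and nobody was required to take prices as given. Even so, they soon traded close to the point at which the curves crossed \citep{smith1962}.

The experiment has proved much easier to repeat than to explain. Most theories of the oral (or continuous) double auction start by specifying a rule of behaviour \citep{easley1993, gode1993, gjerstad1998}, sometimes allowing trades to be undone until the market settles \citep{assadi2015}. Much less is known about the auction as a game. \citet{friedman1984} links equilibrium to competitive outcomes under complete information by imposing a `no congestion' condition at the close. \citet{wilson1987} proposes one particular pattern of play under private information and studies conditions that are necessary for it to be an equilibrium. \citet{ruijgrok2012}, who solves a version that stops after a single trade, singles out a strategic foundation for competitive equilibrium in Smith's auction as probably the most important problem left open.

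Such foundations do exist for other institutions. In the sealed bid double auction, where each trader moves once, equilibria with trade become efficient as the market grows \citep{rustichini1994, cripps2006}. Competitive outcomes also arise when a continuum of traders meet in small groups \citep{gale1986, satterthwaite2007}, and \citet{peters2006} construct an efficient equilibrium of a market made up of ascending auctions. The difficulty with Smith's auction is that it is finite, dynamic and public. Everybody hears a deviation, so everybody can react to it. In the bargaining market of \citet{rubinstein1990}, such reactions support a continuum of non-competitive prices, and competitive outcomes are recovered by restricting attention to simple strategies (see also \citealp{gale2005}).

Recent evidence sharpens the question. \citet{rasooly2022} finds that prices can stay far from competitive levels if each departing trader is replaced from a queue, but tend towards those levels if the queue is removed. He also proves that the \textit{last} price is competitive if trade follows a `Marshallian path', meaning that the keenest traders go first and all mutually beneficial trades are made. This leaves us wanting a theory that derives behaviour from incentives, covers the earlier trades too, and says why replacement matters.

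This paper provides such a theory. The idea can be seen in a market with two buyers who value the good at \pounds100 and three sellers whose cost is \pounds0, so that the competitive price is \pounds0. Could the sellers all ignore a standing bid of \pounds20? If they do, each must expect at least \pounds20, since each could have taken the bid. Together they expect \pounds60, so one of the buyers expects to do no better than if he paid \pounds30. He would gladly bid \pounds29 if this were sure to succeed. There must therefore be a situation in which the sellers ignore a bid of \pounds29 or more. Repeating the argument, they must sometimes ignore \pounds43, then \pounds64, and then \pounds95. But three sellers cannot each expect \pounds95 when the total surplus is \pounds200. So the bid of \pounds20 cannot have been ignored after all.

In Section \ref{standing}, we turn this example into a general result. A buyer who keeps a bid in force slightly above a price at which there is excess supply is almost certain to be served. This is true in every equilibrium, whatever the others infer from his bid and however they react. The same applies to sellers. Each trader can thus secure roughly his competitive profit, and these profits exhaust the available surplus.\footnote{Combining individual guarantees with feasibility is a familiar route to competitive outcomes \citep{gale1986}, and our use of the highest bid that can be ignored is in the spirit of \citet{shaked1984}. The new step is to establish the guarantee in a finite market in which deviations are public.}

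Three results follow. First, in a thick market with $N$ privately informed traders and a price tick of $\epsilon$, every sequential equilibrium wastes at most a fraction of order $\sqrt{\epsilon}+N^{-1/3}(\log N)^{2/3}$ of the gains from trade, and transaction prices converge to the competitive price. To our knowledge, this is the first result to cover all equilibria of an oral double auction with private information. Second, if valuations are commonly known, then a similar conclusion holds with any number of traders, up to a few ticks and the width of the interval of competitive prices. Third, a small group of privately informed traders who experiment and learn from repeated play will eventually obey the same bounds. We also show that an inexhaustible queue of replacements destroys the guarantee: any price between the second lowest cost and the second highest valuation can then persist.

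We describe the auction in Section \ref{auction} and establish the guarantee in Section \ref{standing}. Section \ref{results} states the main theorems. Sections \ref{learning} and \ref{queue} deal with learning and with replacement, and Section \ref{conclusion} lists some questions that we leave open.

\section{The auction}\label{auction}

There are $N\geq 2$ traders. Each is either a buyer who wants one unit or a seller who owns one unit. Prices lie on the grid $\mathcal{G}=\{0,\epsilon,2\epsilon,\dots,1\}$, where $\epsilon=1/K$ is the `tick'. Trader $i$ privately observes a valuation (or cost) $v_i\in\mathcal{G}$. Valuations are drawn independently from commonly known distributions, which may differ across traders and may be degenerate.

A trade at price $p$ gives a profit $\pi_i$ of $v_i-p$ to a buyer and $p-v_i$ to a seller. Those who do not trade earn zero. Trader $i$ maximises the expectation of $u_i(\pi_i)$, where $u_i$ is concave, $u_i(0)=0$, and the slope of $u_i$ on $[0,1]$ lies between $1$ and some constant $L$. Risk neutrality is the case $L=1$.

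Trading takes place in steps, which alternate between the buyers and the sellers, beginning with the buyers. A trader is \textit{active} until he or she has traded. At any time, there is at most one standing bid and one standing ask; initially, there is neither. The rules are as follows.
\begin{enumerate}
\item At a buyers' step, each active buyer either stays silent or calls a bid. A bid must exceed the standing bid (if any) and may not exceed the buyer's valuation. Calls are simultaneous and are heard by everybody.
\item The auctioneer recognises the highest call, breaking ties by a fixed order of seniority. If there is a standing ask and the call is at least as high, then the two traders concerned trade at the standing ask, and both standing offers are erased. Otherwise, the call becomes the standing bid.
\item Sellers' steps are symmetric.
\item The round ends after $2\tau$ consecutive steps in which nobody calls.
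\end{enumerate}

The improvement rule, the erasure of offers after a trade and the closing pause all come from the laboratory protocol in \citet{rasooly2022}. We depart from that protocol by letting the two sides take turns, by settling simultaneous calls on price, and by forbidding loss-making offers.\footnote{Simultaneous calls are also settled on price in the tournament of \citet{rust1994}. The ban on losses is the constraint of \citet{gode1993}; Rasooly reports that 99.5\% of his subjects' offers satisfied it.}

Between two trades, standing bids rise, standing asks fall, and the two never meet. At most $K+1$ offers can therefore stand in this time, and \textit{a round contains fewer than $3NK$ steps in which somebody calls}. In particular, the game is finite, so it has a sequential equilibrium \citep{kreps1982}. From now on, `equilibrium' means sequential equilibrium.

We use only the following standard properties of equilibria in games with observed actions and independent types \citep{fudenberg1991}. After each public history $h$, the traders' beliefs about one another are the marginals of a common product distribution $\mu_h$, which is supported on valuations consistent with the calls made so far. Each factor of $\mu_h$ is updated by Bayes' rule whenever the trader in question takes an action of positive probability. Strategies are optimal after every history, given these beliefs. We write $\E_h$ for expectations under $\mu_h$ and equilibrium play from $h$ onwards.

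We will need the closing pause to be long relative to the time it takes to react. For an error level $\eta>0$, define
\begin{equation}
\tau(\eta)=1+\frac{1}{\eta}\log\frac{6NK}{\eta}.
\end{equation}
Our bounds hold for all $\tau\geq\tau(\eta)$, so they survive as reactions become arbitrarily fast. Finally, we measure the distance from a large market with continuous prices by
\begin{equation}
\delta=\sqrt{\epsilon}+N^{-1/3}(\log N)^{2/3}.
\end{equation}

\section{Standing offers}\label{standing}

Our analysis rests on one very simple strategy.

\begin{definition}
A buyer whose valuation is at least $b\in\mathcal{G}$ \textit{stands on $b$} if, at every buyers' step,
\begin{enumerate}
\item he stays silent if there is a standing bid of at least $b$;
\item he calls $b$ otherwise.
\end{enumerate}
\end{definition}

Such a buyer never pays more than $b$, unless he held a higher standing bid when he began. The question is whether he gets to trade.

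Fix a reference price $P\in\mathcal{G}$ below $b$. At a history $h$, let $S_h$ be the number of active sellers with $v_i\leq P$, let $D_h$ be the number of active buyers with $v_i>P$, and call $Z_h=S_h-D_h$ the \textit{excess supply at $P$}. While our buyer stands on $b$, anybody who buys ahead of him must have bid at least $b$. Each trade thus lowers $D_h$ by one and lowers $S_h$ by at most one. In other words, \textit{a single buyer can stop the excess supply from falling}. To exploit this, he must not start too late.

\begin{definition}
A history $h$ is \textit{open} for $(P,b)$ if
\begin{enumerate}
\item either $h$ is a buyers' step, or there is no standing bid at or below $P$; and
\item either $h$ does not immediately follow a silent step, or there is no standing bid of at least $b$ and $h$ is not a sellers' step at which silence would end the round.
\end{enumerate}
\end{definition}

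The first condition says that no low bid can be accepted before the buyer has spoken. The second says that, if he stands on $b$, the round cannot be ended by a pause that is already under way. The initial history is always open. We can now state the guarantee.\footnote{Proofs appear in Appendix \ref{proofs}.}

\begin{proposition}\label{guarantee}
There is a constant $C_0$, depending only on $L$, for which the following holds. Fix an equilibrium and a history $h$ that is open for $(P,b)$. Suppose that $\tau\geq\tau(\eta)$ and that either
\begin{enumerate}
\item[(a)] valuations are commonly known, $Z_h\geq 1$, $b\geq P+(D_h+1)\epsilon$, and $\eta=\epsilon/(2NL)$; or
\item[(b)] $\E_h[Z_h]\geq\kappa N$ and $b\geq P+\kappa$ for some $\kappa\geq C_0\delta$, and $\eta=\delta^2/L$.
\end{enumerate}
Then an active buyer who stands on $b$ from $h$ onwards, while the others follow the equilibrium, trades with probability at least $1-\eta$.
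\end{proposition}

By symmetry, the same holds for a seller who stands on an ask below $P$. Excess supply is then replaced by \textit{excess demand}: the number of active buyers with $v_i\geq P$, less the number of active sellers with $v_i<P$.

To see why the proposition is true, suppose that we have already proved it for some bid $B'$, and that the sellers are almost certain to ignore a slightly lower standing bid $B$. Each of the $S$ sellers with a cost of at most $P$ could take that bid, so each must expect to earn at least $B-P$ more than she would at the price $P$. This money has to come from the buyers. Only $D$ of them can pay more than $P$, and none of these need give up more than $B'-P$. Hence, roughly,
\[
S\,(B-P)\leq D\,(B'-P).
\]
Since $S>D$, this is impossible when $B$ is close enough to $B'$. So the sellers are unlikely to remain silent through a long pause, and the guarantee extends from $B'$ down to $B$. We start the induction above the top of the grid, where there is nothing to prove.

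Private information creates a further difficulty. Each stage of the induction involves another deviation, which may change beliefs about the deviator arbitrarily, and another spell of silence, which may suggest that supply is scarcer than was thought. We have to show that the excess supply survives all of these revisions. The bids in the argument move away from $P$ geometrically, so about $1/\kappa$ stages suffice (up to logarithms). Meanwhile, the initial probability that much of the excess supply is missing is exponentially small in $\kappa^2N$. Balancing these two quantities gives the cube root in the definition of $\delta$.

\section{Results}\label{results}

Write $\pi_i^*(p)$ for the profit that trader $i$ would earn as a price taker at $p$. This is $(v_i-p)^+$ for a buyer and $(p-v_i)^+$ for a seller. Let $W$ denote the largest possible gains from trade, given the realised valuations.

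We begin with large markets. A market is \textit{$\lambda$-thick} if, for every $p\in\mathcal{G}$, the expected number of buyers with valuation $p$ and the expected number of sellers with cost $p$ are both at least $\lambda\epsilon N$. For example, this holds for a fixed $\lambda>0$ if the two sides are of comparable size and valuations are obtained by rounding draws from densities that are bounded away from zero. The \textit{competitive price} $p^*$ is the lowest grid price at which the initial expected excess supply is non-negative.

\begin{theorem}\label{large}
Fix $\lambda>0$ and $L\geq 1$. There is a constant $C$ such that, in every $\lambda$-thick market with $\tau\geq\tau(\delta^2/L)$, every equilibrium has the following properties.
\begin{enumerate}
\item Every trader, whatever his or her valuation, expects a profit of at least $\pi_i^*(p^*)-C\delta$.
\item The expected gains from trade are at least $\E[W]-C\delta N$.
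\item As $\delta\to 0$, and uniformly over these markets and equilibria,
\[
\frac{1}{N}\,\E\Big[\sum_{\text{trades}}|p-p^*|\Big]\to 0 .
\]
\end{enumerate}
\end{theorem}

Since $\E[W]$ is of order $N$, the share of the surplus that is lost is of order $\delta$ at most. The expected volume of trade is also of order $N$, so the third part says that all but a vanishing share of trades take place near $p^*$.

Three features of the theorem deserve comment. First, it does not select among equilibria. Results for sealed bid auctions must set aside the equilibrium in which nobody trades, whereas here that equilibrium does not exist. (On the other hand, our rate is slower than the rates known for the trading equilibria of sealed bid auctions, and we do not claim that it is sharp.) Second, the theorem concerns prices throughout the round. Third, it assumes neither that traders go in Marshallian order nor that they exhaust the gains from trade.

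We now turn to markets of any size. Suppose that valuations are commonly known, so that equilibrium amounts to subgame perfection. Let $q$ be the largest $k$ for which the $k$-th highest buyer valuation is at least the $k$-th lowest cost, and assume that $q\geq 1$. Let $[p^-,p^+]$ be the interval of competitive prices, and widen it by $q+1$ ticks on each side:
\[
\underline{p}=p^--(q+1)\epsilon,\qquad \overline{p}=p^++(q+1)\epsilon .
\]

\begin{theorem}\label{small}
Suppose that valuations are commonly known and that $\tau\geq\tau(\epsilon/(2NL))$. Let $\Lambda=q(\overline{p}-\underline{p})+\epsilon/2$. Then every equilibrium has the following properties.
\begin{enumerate}
\item Every buyer expects a profit of at least $\pi_i^*(\overline{p})-\epsilon/(2N)$, and every seller expects a profit of at least $\pi_i^*(\underline{p})-\epsilon/(2N)$.
\item The expected gains from trade are at least $W-\Lambda$.
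\item Both $\E\big[\sum_{\text{trades}}(p-\overline{p})\big]$ and $\E\big[\sum_{\text{trades}}(\underline{p}-p)\big]$ are at most $\epsilon/2$.
\item If traders are strictly risk averse, with $u_i''\leq-\rho<0$, then
\[
\E\Big[\sum_{\text{trades}}\operatorname{dist}\big(p,[\underline{p},\overline{p}]\big)^2\Big]\leq\frac{2L\Lambda}{\rho}.
\]
\end{enumerate}
\end{theorem}

The third part says that the average price, meaning expected turnover divided by the expected volume $Q$, lies within $\epsilon/(2Q)$ of the band $[\underline{p},\overline{p}]$. If the competitive price is unique, then $\Lambda\to 0$ as the tick shrinks. In that case, efficiency, each trader's expected profit and the average price all converge to their competitive values, however few traders there are. Under strict risk aversion, so do the individual prices.

The band depends on the valuations only through $q$, $p^-$ and $p^+$. It is therefore the same in both of the treatments in \citet{rasooly2022}, although one is obtained from the other by a drastic downward shift in valuations and costs. Both have $q=3$ and competitive prices of \pounds48--\pounds52, so a tick of \pounds1 gives a band of \pounds44--\pounds56. Up to these few ticks, the invariance that Rasooly identifies as a counterintuitive prediction of supply and demand is also a prediction of strategic equilibrium.

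\section{Understanding the convergence}\label{learning}

Laboratory markets are small, and their subjects do not know one another's valuations. What the subjects do have is repetition. \citet{friedman1993} accordingly made a conjecture in two parts: that the complete information equilibria of the double auction are competitive, and that learning leads traders to act as if information were complete. Theorem \ref{small} establishes a version of the first part, for subgame perfect equilibria. A version of the second then follows from the merging argument of \citet{kalai1993}.

Suppose that the round is repeated indefinitely with the same traders and valuations. Each trader knows his own valuation and has a \textit{forecast}, which assigns probabilities to the others' next actions after any history of calls, including those of earlier rounds. Forecasts may differ across traders and need not ascribe rationality to anybody.

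\begin{definition}
Traders are \textit{$\nu$-learners}, where $0<\nu<1/(K+2)$, if
\begin{enumerate}
\item they randomise independently and give every permitted action a probability of at least $\nu$;
\item subject to this, each trader maximises his expected utility from the current round, given his forecast;
\item the true distribution of the infinite sequence of calls is absolutely continuous with respect to the distribution generated by each trader's forecast and own strategy.
\end{enumerate}
\end{definition}

The first condition says that traders occasionally experiment. The second says that they are sophisticated within a round but do not try to manipulate later rounds. The third says that their forecasts do not rule out the truth. It holds, for instance, if valuations are drawn from a common prior and traders play a Bayesian equilibrium of each round (subject to the first condition) given what they have seen so far, as in \citet{jordan1991}. The true distribution is then a trader's own distribution conditioned on an event of positive probability, namely the others' actual valuations.

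\begin{theorem}\label{learn}
Fix the auction, the valuations and any $\gamma>0$. If $\nu$ is small enough and traders are $\nu$-learners, then the following holds with probability one. In all but finitely many rounds, the distribution of the round's outcome, given the past, is within total variation distance $\gamma$ of the outcome of some equilibrium of the auction with commonly known valuations.
\end{theorem}

When the closing pause is as long as Theorem \ref{small} requires, the bounds of that theorem therefore hold in every sufficiently late round, with an additional error that vanishes with $\nu$. They hold for the \textit{true} supply and demand schedules, which no trader is ever told. Learning gives us no control over which equilibrium is approached, and so it is essential that Theorem \ref{small} covers all of them.

\section{The queue}\label{queue}

Proposition \ref{guarantee} works because keen buyers are used up. A buyer who stands on $b$ may be outbid, but only finitely often, and there are still sellers left when his rivals have gone. We now show that the conclusion fails when this is not so.

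Suppose that valuations are commonly known and that every departing trader is at once replaced by a newcomer with the same valuation, who becomes the most junior trader on that side of the market. This is an idealised version of the design in \citet{rasooly2022}: his queue ran out after four trades, whereas ours never does.\footnote{See \citet{brewer2002} for an earlier experiment with replenished supply and demand, and \citet{gale1987} for the related distinction between stocks and flows of traders.} The supply and demand schedules of the active traders are now constant over time.

\begin{proposition}\label{folk}
Consider the auction with replacement, for any $\tau\geq 1$. Let $p\in\mathcal{G}$ be such that at least two buyers have $v_i\geq p$ and at least two sellers have $v_i\leq p$. Then there is a subgame perfect equilibrium in which trade never stops and every trade takes place at $p$.
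\end{proposition}

The reason is that nobody is rationed. If $p$ is below the competitive price, then willing buyers outnumber willing sellers at every moment. Yet each buyer is served when his turn comes, so none has a reason to offer more.

In Rasooly's symmetric treatment, the proposition supports every price from \pounds28 to \pounds72. In his low values treatment, it supports every price from \pounds0 to \pounds52. Unlike the band in Theorem \ref{small}, this range moves down with the valuations. So did the average prices in the opening halves of his queue sessions, which were \pounds56.0 and \pounds32.3 respectively. The proposition does not predict these particular numbers, but it shows that rational traders need feel no pressure to correct them.

\section{Concluding remarks}\label{conclusion}

We have shown that the oral double auction produces nearly competitive outcomes in all of its equilibria, both in large markets with private valuations and in small markets whose valuations are known or learnt. Three features of the institution do the work. Better offers have priority, so one trader can preserve an imbalance between supply and demand. Offers are firm and open to all, so a generous offer can be ignored only if everybody on the other side expects at least as much. Finally, traders leave for good, so the long side of the market cannot all be served.

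Several questions remain. First, independence means that the competitive price in Theorem \ref{large} can be estimated before trading starts. We do not know whether every equilibrium discovers that price within a single round when there is aggregate uncertainty.

Second, our proofs use the rule that simultaneous calls are settled on price. If the auctioneer instead picked a speaker at random, some trades could slip past a buyer who was trying to keep his bid in force. It would be useful to know whether this changes the conclusion. By contrast, the closing rule matters little: Appendix \ref{proofs} shows that the bounds on profits and efficiency also hold under a sufficiently distant fixed deadline.

Finally, Theorem \ref{learn} does not say how many rounds are needed, whereas laboratory markets often settle within a few. Our argument suggests an experiment that might help. One could plant a confederate who stands on a bid just above the competitive range, and record how often he is served in each round, both with and without a queue.

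\newpage
\appendix

\section{Proofs}\label{proofs}

We use two elementary facts throughout. First, payments cancel. So for any price $P$ and any set of traders who trade only among themselves,
\begin{equation}\label{budget}
\sum_i\pi_i^*(P)-\sum_i\pi_i=\sum_{i\text{ misallocated}}|v_i-P|\;\geq\;0 .
\end{equation}
Here a trader is \textit{misallocated} if he trades although he would make a loss at $P$, or fails to trade although he would make a positive profit at $P$.

Second, profits always lie in $[0,1]$. If a trader has a strategy that yields a profit of at least $r\in[0,1]$ with probability at least $1-\eta$, then under any optimal strategy
\begin{equation}\label{secure}
\E[u_i(\pi_i)]\geq u_i(r)-L\eta\qquad\text{and}\qquad \E[\pi_i]\geq r-L\eta .
\end{equation}
The first inequality holds because $u_i(r)\leq L$. The second follows from the first by Jensen's inequality, since the slope of $u_i$ is at least one.

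\bigskip

\begin{proof}[Proof of Proposition \ref{guarantee}]
Call a step \textit{final} if silence at that step would end the round.

\textit{Step 1: Excess supply cannot fall.} Let buyer $i$ stand on some $b'>P$ from a history that is open for $(P,b')$, and consider the time during which he is active. At each buyers' step, either he calls $b'$ or the standing bid is already at least $b'$. So any recognised bid is at least $b'$, and after the step there is either no standing bid or a standing bid of at least $b'$. If the starting history is a sellers' step, its standing bid (if any) exceeds $P$. Every trade therefore removes a buyer whose valuation exceeds $P$, along with one seller. It follows that $Z$ does not fall, for any valuations consistent with the calls. Nor does $Z^{-i}$, the excess supply computed without buyer $i$.

\textit{Step 2: A ladder of bids and histories.} We construct a number $b_0\in(P,b]$, an integer $m$, a weakly increasing map $f$ on the multiples of $\epsilon$ that are at least $b_0$, and sets of histories $H_0\supseteq H_1\supseteq\dots\supseteq H_m$ with the following properties.
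\begin{itemize}
\item[(L1)] We have $h\in H_m$. Also, $f(B)>B$ and the $m$-th iterate satisfies $f^m(B)>1$ for all $B\geq b_0$.
\item[(L2)] Let $\ell\geq 1$, and let a buyer stand on $b'\geq b_0$ from a history in $H_\ell$ that is open for $(P,b')$. With probability at least $1-\eta/2$, play stays in $H_{\ell-1}$ for as long as he is active.
\item[(L3)] For all $g\in H_0$ and $B\geq b_0$,
\[
\E_g[Z_g]\,(B-P)>\E_g[D_g]\,\big(f(B)-B\big)+NL\eta .
\]
\end{itemize}

In case (a), take $b_0=P+(D_h+1)\epsilon$, $f(B)=B+\epsilon$ and $m=K+1$. Let every $H_\ell$ consist of the histories $g$ with $Z_g\geq 1$ and $D_g\leq D_h$. Property (L1) is immediate, and (L2) follows from Step 1. In (L3), the left side is at least $(D_h+1)\epsilon$ and the right side is at most $D_h\epsilon+\epsilon/2$.

In case (b), take $C_0\geq 5$. Since $C_0\delta\leq\kappa\leq 1$, we then have $N\geq 3$ and $\kappa\geq\delta\geq N^{-1/3}$. Let $b_0=P+\kappa$ and $m=\lfloor 8\kappa^{-1}\log N\rfloor$. Let $f(B)$ be the smallest multiple of $\epsilon$ that is at least $B+\kappa(B-P)/8$, and define
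\[
H_\ell=\Big\{g:\ \mu_g\big(Z_g<\tfrac{1}{2}\kappa N+\ell\big)\leq\frac{\kappa}{8}\Big(\frac{\eta}{2}\Big)^{\ell}\Big\}.
\]

To check (L1), note that $m\geq 7\kappa^{-1}\log N$, so
\[
f^m(B)-P\geq\kappa(1+\kappa/8)^m\geq\kappa e^{\kappa m/16}\geq\kappa N^{7/16}>1 .
\]
Next, $\kappa^3N\geq C_0^3(\log N)^2$, which implies that $m\leq\kappa N/4$. Under $\mu_h$, the variable $Z_h$ is a sum of at most $N$ independent terms, each with a range of length at most one. Hoeffding's inequality therefore gives
\[
\mu_h\big(Z_h<\tfrac12\kappa N+m\big)\leq e^{-\kappa^2N/8}.
\]
Moreover, if $C_0$ is large enough in terms of $L$,
\[
\log\frac{8}{\kappa}+m\log\frac{2}{\eta}\leq\log(8N)+\frac{8\log N\,\log(2LN)}{\kappa}\leq\frac{C_0^3(\log N)^2}{8\kappa}\leq\frac{\kappa^2N}{8}.
\]
Hence $h\in H_m$.

To check (L2), let buyer $i$ start standing at $h'\in H_\ell$, and let $F$ be the event that $Z^{-i}_{h'}<\frac12\kappa N+\ell$. Since $Z^{-i}_{h'}\geq Z_{h'}$, we have $\mu_{h'}(F)\leq(\kappa/8)(\eta/2)^\ell$. At any later history $g$ at which $i$ is active, Step 1 gives $Z_g\geq Z_g^{-i}-1\geq Z_{h'}^{-i}-1$. So, whatever is believed about $i$,
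\[
\mu_g\big(Z_g<\tfrac12\kappa N+\ell-1\big)\leq\mu_g(F).
\]
The event $F$ concerns only the other traders. They follow the equilibrium, so beliefs about them are updated by Bayes' rule, and $\mu_g(F)$ is a non-negative martingale as play unfolds. By Doob's maximal inequality, the probability that it ever exceeds $(\kappa/8)(\eta/2)^{\ell-1}$ is at most $\eta/2$.

To check (L3), let $g\in H_0$. Since $Z_g\geq-N$, we have $\E_g[Z_g]\geq\frac12\kappa N(1-\kappa/8)-\kappa N/8\geq\kappa N/4$. Using $f(B)-B\leq\kappa(B-P)/8+\epsilon$ and $\epsilon\leq\delta^2$,
\[
\E_g[Z_g](B-P)-\E_g[D_g]\big(f(B)-B\big)\geq N\Big(\frac{\kappa^2}{8}-\delta^2\Big)>N\delta^2=NL\eta .
\]

\textit{Step 3: The induction.} We prove the following claim for $\ell=0,\dots,m$.
\begin{quote}
If $b'\geq b_0$, $f^\ell(b')>1$ and $h'\in H_\ell$ is open for $(P,b')$, then any active buyer who stands on $b'$ from $h'$ trades with probability at least $1-\eta$.
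\end{quote}
By (L1), the case $\ell=m$ gives the proposition. The case $\ell=0$ is vacuous, since nobody can stand on a price above one. Suppose that the claim holds for $\ell-1$, and take $b'$ and $h'$ as in the claim for $\ell$.

Consider any non-final sellers' step $g\in H_{\ell-1}$ with a standing bid $B\geq b'$. We first show that \textit{some seller calls at $g$ with probability at least $\eta$}. Suppose not. Any active seller $j$ with $v_j\leq P$ can call $B$, and she then sells at $B$ whenever the other sellers are silent. By (\ref{secure}),
\begin{equation}\label{sellers}
\E_g[\pi_j\mid v_j]\geq\pi_j^*(P)+(B-P)-L\eta .
\end{equation}
Now let $B'=f(B)$. Then $f^{\ell-1}(B')\geq f^\ell(b')>1$, and $g$ is open for $(P,B')$ because $P<B<B'$ and $g$ is not final. By the induction hypothesis and (\ref{secure}), any active buyer $k$ with $v_k\geq B'$ expects at least $v_k-B'-L\eta$. The same bound is trivial if $v_k<B'$. So every active buyer with $v_k>P$ satisfies
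\begin{equation}\label{buyers}
\E_g[\pi_k\mid v_k]\geq\pi_k^*(P)-(B'-P)-L\eta .
\end{equation}
All other active traders have $\pi^*(P)=0$ and earn at least zero. We average these bounds under the common belief $\mu_g$, add them over the active traders, and apply (\ref{budget}). This yields
\[
\E_g[S_g]\,(B-P)\leq\E_g[D_g]\,(B'-P)+NL\eta ,
\]
which contradicts (L3).

Now let buyer $i$ stand on $b'$ from $h'$. If he fails to trade, then he is active throughout the closing pause. Because $h'$ is open, this pause begins either at $h'$ or immediately after a subsequent call. There are thus at most $3NK$ occasions on which it can begin. Since $i$ is silent during the pause, the standing bid is at least $b'$ throughout it. The pause also contains at least $\tau-1$ non-final sellers' steps.

At each history $g$ that is reached, the conditional distribution of the sellers' costs is given by $\mu_g$. Hence, on each occasion, the probability that such a pause follows with all of its histories in $H_{\ell-1}$ is at most $(1-\eta)^{\tau-1}$. Together with (L2), this bounds the probability that $i$ fails to trade by
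\[
\frac{\eta}{2}+3NK\,e^{-\eta(\tau-1)}\leq\eta .
\]
This completes the induction.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{large}]
\textit{Parts 1 and 2.} By the definition of $p^*$, both the expected excess supply and the expected excess demand at $p^*$ are non-negative. Raising the price by one tick raises the expected excess supply by at least $2\lambda\epsilon N$. Let $\kappa=C_0\delta$, let $P$ be the smallest multiple of $\epsilon$ that is at least $p^*+\kappa/(2\lambda)$, and let $b$ be the smallest multiple of $\epsilon$ that is at least $P+\kappa$.

If $b\leq 1$, then Proposition \ref{guarantee}(b) applies at the initial history. By (\ref{secure}), every buyer then expects at least $\pi_i^*(b)-\delta^2$. If $b>1$, this bound is trivial. Since $\pi_i^*(b)\geq\pi_i^*(p^*)-(b-p^*)$ and $b-p^*\leq\kappa/(2\lambda)+\kappa+2\epsilon$, part 1 follows for buyers. Sellers are symmetric. Part 2 follows by adding up, because $W\leq\sum_i\pi_i^*(p^*)$ by (\ref{budget}).

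\textit{Part 3.} Take any sequence of markets and equilibria along which $\delta\to 0$, so that $N\to\infty$ and $\epsilon\to 0$. Fix $y_0\in(0,1/4)$, and choose multiples $x$ and $y$ of $\epsilon$ such that $y\to y_0$ and $x\to\lambda y_0^3/(100L)$. (Thickness implies that $\lambda\leq 1/2$.) All statements below hold far enough along the sequence. We will show that the expected number of trades above $p^*+2y$ is at most $(y/2+o(1))N$. We may assume that $p^*+2y<1$.

\textit{Step 1: The market stays balanced.} Define three sets of traders:
\begin{itemize}
\item $A_1$ contains the sellers with costs in $(p^*+x,\,p^*+2x]$;
\item $A_2$ contains the buyers with valuations in $[p^*-2x,\,p^*-x)$;
\item $A_3$ contains the sellers with costs in $(p^*+x,\,p^*+y/2]$.
\end{itemize}
By thickness, $\E|A_1|$ and $\E|A_2|$ are at least $\lambda xN$, and $\E|A_3|\geq\lambda yN/3$. At a history $h$, let $Y^1_h$ be the excess supply at $p^*+2x$, let $Y^2_h$ be the excess demand at $p^*-2x$, and let $Y^3_h$ be the number of active members of $A_3$. Put $\theta_1=\theta_2=\lambda x/4$ and $\theta_3=\lambda y/8$. Call $h$ \textit{balanced} if $\E_h[Y^k_h]\geq\theta_kN$ for each $k$, and \textit{strongly balanced} if $\E_h[Y^k_h]\geq2\theta_kN$ for each $k$. If $p^*<3x$, we omit $k=2$ throughout. It serves only to show that sellers can secure $\pi_i^*(p^*-3x)$, which is then zero.

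Let $X$ be the number of traders with $|v_i-p^*|>x$ who end the round misallocated relative to $p^*$. By (\ref{budget}) and part 1, $\E[X]\leq C\delta N/x=o(N)$. We claim that $Y^k_h\geq|A_k|-X$ at every history along the path of play. For $k=3$, this holds because a member of $A_3$ who trades is counted in $X$. For $k=1$, note that each active buyer with a valuation above $p^*+2x$ either never trades, or trades with a seller whose cost exceeds $p^*+2x$, or trades with an active seller whose cost is at most $p^*+2x$. Buyers of the third kind cancel against their partners in $Y^1_h$. So $Y^1_h$ is at least $|A_1|$, less the number of members of $A_1$ who trade, the number of buyers of the first kind, and the number of partners of buyers of the second kind. These three groups are disjoint, and all are counted in $X$. The case $k=2$ is symmetric.

Along the equilibrium path, $\E_h[X]$ is a non-negative martingale with mean $o(N)$, and $\E_h|A_k|$ is a martingale with variance at most $N$. By Doob's inequalities, with probability $1-o(1)$ every history on the path is strongly balanced.

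\textit{Step 2: Generous bids are accepted at once.} Let $g$ be a balanced sellers' step at which a bid $B>p^*+y$ has just become the standing bid. Let $s$ be the probability that no seller accepts it at $g$. We claim that $s\leq y/2$.

The history $g$ is open for a buyer who stands on $p^*+3x$ with reference price $p^*+2x$. It is also open for a seller who stands on $p^*-3x$ with reference price $p^*-2x$. We apply Proposition \ref{guarantee}(b) with $\kappa=\lambda x/4$. It shows that every active trader, except perhaps the holder of the standing bid, expects at least $\pi_i^*(p^*)-3x-\delta^2$.

An active member of $A_3$ has $\pi_i^*(p^*)=0$. By calling $B$, she earns at least $y/2$ with probability at least $s$. Since $\pi\leq u_i(\pi)\leq L\pi$, her expected profit in equilibrium is at least $sy/(2L)$. Adding up and using (\ref{budget}),
\[
\frac{\lambda yN}{8}\cdot\frac{sy}{2L}\leq N(3x+\delta^2)+1 .
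\]
Hence $s\leq 48Lx/(\lambda y^2)+o(1)\leq y/2$.

\textit{Step 3: Bids do not jump.} Let $h$ be a strongly balanced buyers' step with no standing bid above $p^*+y$. We claim that, with probability one, this step produces neither a trade nor a standing bid above $p^*+2y$.

Let $\beta$ be the highest bid called with positive probability at $h$. If there is none, or if $\beta\leq p^*+2y$, there is nothing to prove. Otherwise, let $i$ be the most senior buyer who calls $\beta$ with positive probability, and let $v_i$ be a valuation with which he does so. If he calls $\beta$, he is sure to be recognised. He could instead stand on $p^*+y+\epsilon$, for which $h$ is open. By Proposition \ref{guarantee}(b) and (\ref{secure}), his expected profit from calling $\beta$ is at least
\begin{equation}\label{jump}
v_i-p^*-y-o(1).
\end{equation}

Suppose first that there is a standing ask $\alpha\leq\beta$. His profit is then $v_i-\alpha$, so (\ref{jump}) gives $\alpha\leq p^*+2y$. Any trade at $h$ takes place at $\alpha$, and any new standing bid is below $\alpha$, so the claim holds.

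Suppose instead that there is no such ask, so that his call makes $\beta$ the standing bid. Nobody leaves the market. The change in beliefs about $i$ moves the expectation of each $Y^k$ by at most one. The change in beliefs about the others moves it by an amount with mean zero and variance at most $N$. By Chebyshev's inequality, the next history is balanced with probability $1-o(1)$. Step 2 then shows that his expected profit is at most $v_i-\beta+y/2+o(1)$. Since $\beta>p^*+2y$, this contradicts (\ref{jump}).

\textit{Step 4: Counting.} Divide the round into spells, starting a new spell after each trade. There are at most $N$ of them. Consider a path on which every history is strongly balanced. By Step 3, a spell can end in a trade above $p^*+2y$ only if it contains a buyers' step with a standing bid above $p^*+y$. This requires that the first such bid in the spell was not accepted at once. By Step 2, the probability that a given spell contains such a refusal at a balanced history is at most $y/2$. With Step 1, the expected number of trades above $p^*+2y$ is therefore at most $(y/2+o(1))N$.

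The same bound holds for trades below $p^*-2y$. Thus $\limsup N^{-1}\E\sum_{\text{trades}}|p-p^*|\leq 3y_0$, and $y_0$ was arbitrary.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{small}]
Write $w_1\geq w_2\geq\dots$ for the buyers' valuations and $c_1\leq c_2\leq\dots$ for the sellers' costs. Then $p^+=\min\{w_q,c_{q+1}\}$ and $p^-=\max\{c_q,w_{q+1}\}$, where terms that do not exist are omitted.

Take $P=p^+$ at the initial history. If $p^+=w_q$, then $D\leq q-1$ and $S\geq q$. Otherwise, $p^+=c_{q+1}<w_q$, so $S\geq q+1$, and $D=q$ by the definition of $q$. In both cases, $Z\geq1$ and $D\leq q$. Proposition \ref{guarantee}(a) therefore applies to any buyer who can stand on $\overline{p}$, and symmetrically to sellers. Let $r_i=\pi_i^*(\overline{p})$ for buyers and $r_i=\pi_i^*(\underline{p})$ for sellers. Then (\ref{secure}) holds for every trader with $r=r_i$ and $L\eta=\epsilon/(2N)$; it is trivial when $r_i=0$. This proves part 1.

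Part 2 follows because
\[
\sum_ir_i\geq\sum_{k\leq q}\big(w_k-\overline{p}+\underline{p}-c_k\big)=W-q(\overline{p}-\underline{p}).
\]

For part 3, a buyer who trades at $p$ has $p-\overline{p}\leq r_i-\pi_i$, and a buyer who does not trade has $0\leq r_i-\pi_i$. Adding over buyers and using part 1 gives the first bound. The second is symmetric.

For part 4, let $e_i=\E[\pi_i]-r_i+L\eta$. Then $e_i\geq 0$ and $\sum_ie_i\leq\Lambda$. By (\ref{secure}) and Taylor's theorem,
\[
u_i(r_i)-L\eta\leq\E[u_i(\pi_i)]\leq u_i(r_i)+u_i'(r_i)(e_i-L\eta)-\frac{\rho}{2}\,\E\big[(\pi_i-r_i)^2\big].
\]
Since $1\leq u_i'\leq L$, this gives $\E[(\pi_i-r_i)^2]\leq 2Le_i/\rho$. A buyer who pays $p>\overline{p}$ has $(\pi_i-r_i)^2=(p-\overline{p})^2$, and a seller who receives $p<\underline{p}$ has $(\pi_i-r_i)^2=(\underline{p}-p)^2$. Adding over traders completes the proof.
\end{proof}

\bigskip

\noindent\textbf{Fixed deadlines.} Suppose that the round instead ends after a fixed number of steps $T$. Let $\tau\geq\tau(\eta)$ be an integer, and add to the definition of $H_\ell$ the requirement that more than $6NK\tau\ell$ steps remain. In Step 3 of the proof of Proposition \ref{guarantee}, drop the second condition of openness, and split the $6NK\tau$ steps from $h'$ onwards into $3NK$ blocks of $2\tau$ steps. One of these blocks must be silent. If the buyer is still active at its end, this block can play the part of the closing pause, and the same estimate applies. Since $m\leq\max\{N,K+1\}$, the guarantee holds at the initial history whenever $T>6NK\tau\max\{N,K+1\}$. Parts 1 and 2 of Theorem \ref{large} and all of Theorem \ref{small} use nothing more, so they also hold under such a deadline.

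\bigskip

\begin{proof}[Proof of Theorem \ref{learn}]
Let $\Gamma$ be the one-round game in which the true valuations are commonly known. Let $\Gamma_\nu$ be the same game with every permitted action required to have probability at least $\nu$. Given the earlier rounds, play in round $t$ is described by a profile $\sigma^t$ of behaviour strategies in $\Gamma_\nu$.

We use the theorem of \citet{blackwell1962}: if one distribution on sequences from a finite set is absolutely continuous with respect to another, then almost surely under the first, the total variation distance between their conditional distributions of the future given the past tends to zero. We apply it to the sequence of rounds. Almost surely, the distance between each trader's predicted distribution of round $t$ and the distribution generated by $\sigma^t$ tends to zero.

Under $\sigma^t$, every history of $\Gamma$ has a probability that is bounded away from zero uniformly in $t$. So, at every history of $\Gamma$, the difference between trader $i$'s forecast and the behaviour prescribed by $\sigma^t_{-i}$ tends to zero. Since $\Gamma$ is finite, the difference between the forecast and true expected utilities of his strategies tends to zero, uniformly over those strategies. Every limit point of $(\sigma^t)$ is therefore a Nash equilibrium of $\Gamma_\nu$. By compactness, the distance from $\sigma^t$ to the set of such equilibria tends to zero.

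Every limit of Nash equilibria of $\Gamma_\nu$ as $\nu\to0$ is a perfect equilibrium of $\Gamma$, and is therefore subgame perfect \citep{selten1975}. The distribution of outcomes is continuous in the strategies. By compactness again, if $\nu$ is small enough, then the outcome of every Nash equilibrium of $\Gamma_\nu$ is within $\gamma/2$ of the outcome of some subgame perfect equilibrium of $\Gamma$. The theorem follows.
\end{proof}

\bigskip

\begin{proof}[Proof of Proposition \ref{folk}]
Call a buyers' step \textit{live} if there is no standing bid of at least $p$. Call a sellers' step live if there is no standing ask of at most $p$. Since a standing bid is always below a standing ask, any configuration of standing offers makes at least one side's step live. Call a step \textit{exceptional} if it is not live and silence would end the round.

We prescribe the following play at non-exceptional steps. At a live buyers' step with a standing ask $\alpha<p$, every buyer with $v_i\geq\alpha$ calls $v_i$. At any other live buyers' step, every buyer with $v_i\geq p$ calls $p$. In all other cases, buyers are silent. Sellers behave symmetrically.

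At least two traders are meant to call at each live step, and an exceptional step always follows a silent live step. So if at most one trader deviates, play never passes from a non-exceptional history to an exceptional one. At an exceptional history, the next history is either terminal or non-exceptional. We let the traders who move there play any Nash equilibrium of the finite one-step game defined by the resulting continuation payoffs.

It remains to check that a buyer cannot gain by deviating from a non-exceptional history onwards; sellers are symmetric. There are three cases.

Case 1: he holds a standing bid of at least $p$. It will be accepted at the next sellers' step, and any call that he makes can only raise the price that he pays.

Case 2: there is a standing ask $\alpha<p$. It will go to the highest caller at the next buyers' step, whatever he does. If $v_i<\alpha$, he cannot obtain it. Otherwise, calling $v_i$ obtains it whenever any permitted call would. Obtaining it yields $v_i-\alpha\geq(v_i-p)^+$, and failing to obtain it leads to Case 3.

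Case 3: neither of the above holds. The sellers will never post an ask below $p$ or accept a bid below $p$, so no strategy earns him more than $(v_i-p)^+$. The prescribed strategy earns exactly this amount. Indeed, after at most one further trade, the buyers with valuations of at least $p$ are served at $p$ in order of seniority, and only finitely many of them are senior to him.

The strategies therefore form a subgame perfect equilibrium. On its path, trade never stops and always takes place at $p$.
\end{proof}

\end{document}
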